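\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\bG}{\mathbf G}
\title{Quantum unique ergodicity for non-self-adjoint elliptic operators with a small random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenfunctions of second order semi-classical elliptic operators with complex coefficients on a torus of dimension $n\ge3$, perturbed by a polynomially small Gaussian potential. Under a non-degeneracy condition on the symbol, with probability $1-O(h^\infty)$, all eigenfunctions in a given spectral region are extended and equidistribute in phase space. The limit measure lives on one half of the energy surface, and its density in position space is the square root of a symplectic volume.

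\medskip\centerline{\bf R\'esum\'e}
Nous \'etudions les fonctions propres d'op\'erateurs elliptiques semi-classiques non auto-adjoints sur un tore de dimension $n\ge3$, en pr\'esence d'un petit potentiel gaussien. Sous une condition de non-d\'eg\'en\'erescence, elles sont toutes \'etendues et s'\'equir\'epartissent selon une mesure explicite, avec une probabilit\'e $1-O(h^\infty)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Small random perturbations make the eigenvalues of many non-self-adjoint operators follow Weyl's law. The underlying instability comes from quasimodes, which exist at every point where the symbol satisfies H\"ormander's condition $\frac1{2i}\{p,\overline p\}>0$; see \cite{DSZ}. M.~Hager \cite{Ha} obtained the Weyl law for random potentials on the line, Hager and J.~Sj\"ostrand \cite{HS} for non-local perturbations in any dimension, and Sj\"ostrand \cite{Sj} for potentials on compact manifolds. From the last result, W.~Bordeaux Montrieux and Sj\"ostrand \cite{BMS} derived an almost sure law for large eigenvalues. Later developments are described in \cite{Vo,Be}.

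Much less is known about the eigenfunctions. A.~Basak, M.~Vogel and O.~Zeitouni \cite{BVZ} proved localization for noisy Toeplitz matrices, which have one degree of freedom. Quantum unique ergodicity is known for the singular vectors of a matrix perturbed by a full random matrix of norm of order one \cite{CEHS}. For potentials in higher dimension we know of no earlier result, and the question is of Anderson type. The quasimodes have width $\sqrt h$ and a potential couples only those which overlap, so the effective model has about $h^{-1/2}$ cells in each direction. Making the potential smaller does not weaken the disorder, since the quasimodes are degenerate to all orders in $h$.

We show here that in dimension at least three all the eigenfunctions are extended, and we find their semi-classical measure.

Let $X=\mathbf R^n/\mathbf Z^n$, $n\ge3$, and
\begin{equation}
P=\sum_{j,k}hD_j\,g_{jk}(x)\,hD_k+V(x),\qquad p(x,\xi)=g(x)\xi\cdot\xi+V(x).
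\end{equation}
Here $g$ and $V$ are smooth and complex valued, $g$ is symmetric and $\re g>0$. Thus $P$ equals its transpose, which is the symmetry assumed in \cite{Sj,BMS}. Put
$$
b=\frac1{2i}\{p,\overline p\},\qquad \Sigma_{z,x}=\{\xi\in\mathbf R^n;\ p(x,\xi)=z\},
$$
where $\{f_1,f_2\}=\partial_\xi f_1\cdot\partial_xf_2-\partial_xf_1\cdot\partial_\xi f_2$. We say that $z\in\mathbf C$ has the property $\mathcal P$ if, for every $x\in X$,
\begin{itemize}
\item $\Sigma_{z,x}$ is non-empty and $d_\xi\re p$, $d_\xi\im p$ are independent on it;
\item no component of $\Sigma_{z,x}$ is contained in an affine hyperplane or in $\{b=0\}$.
\end{itemize}
For example, let $c_0,\dots,c_n$ be distinct reals with $c_1<c_0<c_2$, and
$$
p=\sum_1^n(1+ic_j)\xi_j^2+\epsilon e^{i\vartheta},\qquad\vartheta=2\pi(x_1+x_2).
$$
If $\epsilon>0$ is small, every $z$ near $1+ic_0$ has the property $\mathcal P$. Indeed, the complexified fibres are smooth irreducible intersections of two quadrics, lying in no hyperplane, and $b=-4\pi\epsilon\sum_{j=1}^2(\cos\vartheta+c_j\sin\vartheta)\xi_j$ is a non-zero linear form for every $x$.

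Define the Liouville measure on $\Sigma_{z,x}$ by $d\xi=d\sigma_{z,x}\,d\re z\,d\im z$, and put
\begin{equation}
d\nu_z=b_+\,d\sigma_{z,x}\,dx,\qquad
\varrho_z(x)=\int b_+\,d\sigma_{z,x},\qquad
d\mu_z=\frac{\varrho_z(x)^{-1/2}\,d\nu_z}{\int_X\varrho_z^{1/2}dx},
\end{equation}
where $b_+=\max(b,0)$. Then $\nu_z$ is the symplectic volume on $\{p=z,\ b>0\}$ and $\mu_z$ is a probability measure.

The perturbed operator is
\begin{equation}\label{model}
P_\omega=P+\delta q_\omega,\qquad
q_\omega(x)=\sum_{h\langle2\pi k\rangle\le R}\alpha_k(\omega)e^{2\pi ik\cdot x},\qquad\delta=h^N,
\end{equation}
with independent standard complex Gaussians $\alpha_k$ and $R_0\le R\le O(h^{-M})$. The constant $R_0$ is large, $M\ge0$ is arbitrary, and $N$ is any number $\ge N_0(n,M)$. When $R$ is a suitable power of $1/h$, this is the Gaussian perturbation to which the theorem of \cite{Sj} is applied in \cite[Section 3]{BMS}. A small disc around a point with the property $\mathcal P$ then contains $\asymp h^{-n}$ eigenvalues.

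Our main result is the following, where $\Op$ is the $h$-Weyl quantization.

\begin{theo}\label{main}
Let $K\subset\mathbf C$ be a compact set of points with the property $\mathcal P$. Let $a\in C_0^\infty(T^*X)$ and $\gamma>0$. With probability $1-O(h^\infty)$, for every eigenvalue $z\in K$ of $P_\omega$ and every corresponding normalized eigenfunction $u$,
\begin{equation}\label{que}
\Big|(\Op(a)u|u)-\int a\,d\mu_z\Big|\le\gamma.
\end{equation}
The same holds for all $z\in K$ and normalized $u$ with $\|(P_\omega-z)u\|\le\delta h^n$.
\end{theo}

This gives an almost sure statement about all sequences of eigenfunctions.

\begin{theo}\label{as}
Let $h_j=1/j$. Almost surely, whenever $u_j$ is a normalized eigenfunction of $P_\omega$ for $h=h_j$, with eigenvalue $z_j\in K$ and $z_j\to z$, the semi-classical measure of $(u_j)$ is $\mu_z$. In particular
$$
|u_j(x)|^2dx\rightharpoonup\frac{\sqrt{\varrho_z(x)}\,dx}{\int_X\sqrt{\varrho_z}}.
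$$
\end{theo}

Informally, $\varrho_z(x)$ is the density of quasimodes above $x$. The potential spreads their singular values over a width proportional to $\sqrt{\varrho_z(x)}$, so the density left at zero is $\varrho_z/\sqrt{\varrho_z}$. The limit is therefore neither the Liouville measure nor, in general, the symplectic volume. No dynamical assumption is needed. We do not treat $n\le2$, energy surfaces whose projection to $X$ has critical points, or the fixed potential with decaying variances of \cite{BMS}.

The proof reduces the problem to a matrix of size $\asymp h^{1-n}$ and turns on the potential gradually, following the resolvent along a characteristic. This method is used for Wigner matrices in \cite{SW} and for band matrices in \cite{YY,DYYY}; see also \cite{BDH} for the Anderson model. We have no translation invariance, and instead of estimating the diffusion kernel pointwise we control its Dirichlet form with a \emph{relative} error. The use of matrix concentration for such a purpose comes from spectral sparsification \cite{SS}. The last part of the potential acts as a mean-field matrix. There we apply a theorem of A.~Bandeira, M.~Boedihardjo and R.~van Handel \cite{BBH}, with a Fock space computation in the spirit of \cite{Le,PH}. The Gaussian symbol in Section \ref{ker} is classical in the theory of double characteristics \cite{Bo}.

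\medskip\noindent{\bf Conventions.} Estimates are uniform in $z\in K$ and $x\in X$, for $h$ small. We write w.o.p.\ for ``with probability $1-O(h^\infty)$''; polynomially many such events may be intersected. The number $\epsilon>0$ is arbitrarily small, and $f_1\lesssim f_2$ means $f_1\le C_\epsilon h^{-C\epsilon}f_2$ with $C$ independent of $\epsilon$. The sign $\equiv$ denotes equality modulo $O(h^\infty)$ smoothing operators. We use the calculus of \cite{Zw}, including the classes $S_\rho$, $0\le\rho\le1/2$.

\section{Volumes in the fibres}

\begin{prop}\label{vol}
There is $\kappa\in]0,1]$ with the following property. If $\ell$ is either $b(x,\cdot)$ or a real affine function with unit gradient, then for $0<r\ll1$ and $t>0$,
$$
\operatorname{vol}\{\xi;\ |p(x,\xi)-z|\le r,\ |\ell(\xi)|\le t\}\le Cr^2\min(1,t)^\kappa.
$$
Moreover $\varrho_z(x)$ is Lipschitz and bounded below by a positive constant.
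\end{prop}

\begin{proof}
The fibres are compact real analytic manifolds, and the polynomial $\ell$ vanishes identically on none of their components. So at each zero of $\ell$ there are coordinates on the fibre in which some derivative $\partial_1^k\ell$ is non-zero. This persists when $(z,x,\xi,\ell)$ moves slightly. The preparation theorem gives the local bound $O(t^{1/k})$ for the measure of $\{|\ell|\le t\}$, as in \cite[Proposition 2.3]{BMS}. Only a compact family of affine functions matters, so we get a uniform bound on the fibres above a neighbourhood of $K$. Now integrate over the disc $D(z,r)$.

The fibres depend smoothly on $(z,x)$ and $b_+$ is Lipschitz, so $\varrho$ is Lipschitz. It is positive because $p$ is even and $b$ is odd in $\xi$.
\end{proof}

\section{The approximate kernel}\label{ker}

Fix $z\in K$ and write
$$
A=P-z,\qquad w=p-z,\qquad m=\sqrt{\varrho_z},\qquad\cN=(2\pi h)^{1-n},
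$$
$$
\Pi=1_{[0,h^{3/2}]}(A^*A),\qquad\Pi'=1_{[0,h^2\delta^2]}(A^*A),\qquad E=\operatorname{Ran}\Pi.
$$
Since $A$ equals its transpose, the projection associated in the same way with $AA^*$ is $\overline\Pi$, and $A\Pi=\overline\Pi A$.

Let $\chi\in C_0^\infty(\mathbf C;[0,1])$ have small support and equal $1$ near $0$. Put $r=h^{1/2-\epsilon}$ and $Q=\Op(\chi(w/r))$. For $0\le t\le h^{3/4}$, the operators $A^*A-t^2$ and $AA^*-t^2$ are elliptic in the $S_{1/2-\epsilon}$ calculus where $|w|\ge r/C$. Hence
\begin{equation}\label{tube}
\Pi\equiv Q\Pi,\qquad\overline\Pi\equiv Q\overline\Pi,\qquad\|Q\delta_x\|^2\lesssim\cN.
\end{equation}
The last bound comes from Plancherel's formula: if a symbol is bounded in $S_{1/2-\epsilon}$ and its support has fibres of volume $\le v$, then its quantization $B$ satisfies $\|B\delta_x\|^2\le Ch^{-n}v+O(h^\infty)$.

Let $\theta\in C^\infty(\mathbf R;[0,1])$ vanish on $]-\infty,1]$ and equal $1$ on $[2,\infty[$. For $h^{\epsilon_0}\le\gamma\le1$, with $\epsilon_0$ small, put
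$$
T_\gamma=\Op(\pi_\gamma),\qquad\pi_\gamma=2\chi(w)\theta(b/\gamma)e^{-|w|^2/(hb)}.
$$

\begin{prop}\label{proj}
There is $c>0$ such that
\begin{equation}\label{dens}
\Pi(x,x)=\cN(m(x)^2+O(h^c)),\qquad\|(\Pi-\Pi')\delta_x\|\le h^c\sqrt\cN,
\end{equation}
and $\cN^{-1}\tr(\Op(a)\Pi)=\int a\,d\nu_z+O(h^c)$ for $a\in C_0^\infty$. For every $\epsilon'>0$ there is $c'>0$ such that
\begin{equation}\label{tight}
\int_{|x'-x|\ge h^{1/2-\epsilon'}}|\Pi(x',x)|^2dx'\le h^{c'}\cN.
\end{equation}
For fixed $\gamma$ we have
\begin{equation}\label{Tfix}
AT_\gamma=O(h),\qquad T_\gamma=\Pi'T_\gamma+O(h^{1/4}).
\end{equation}
\end{prop}

\begin{proof}
\emph{Intermediate singular values.} Let $Ae=tf$ and $A^*f=te$, with $e,f$ normalized and $h\delta\le t\le h^{3/4}$. Let $B$ have a real, compactly supported symbol in $S_{\epsilon_0}$, supported in $\{b\le-\gamma\}$. Since $[A^*,A]$ has principal symbol $-2hb$,
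$$
h\gamma\|Be\|^2-O(h^\infty)\le\|ABe\|^2=t^2\|Be\|^2+\tfrac12([B,[A^*A,B]]e|e).
$$
Thus $\|Be\|^2\le Ch^{1-5\epsilon_0}\|\widetilde Be\|^2+O(h^\infty)$, with a slightly larger cutoff $\widetilde B$. Iteration shows that $e$ is microlocally $O(h^\infty)$ in $\{b\le-\gamma\}$. So is $f=t^{-1}Ae$. Exchanging $A$ and $A^*$ treats $\{b\ge\gamma\}$. Hence
\begin{equation}\label{gap}
(\Pi-\Pi')B\equiv0\quad\text{if the symbol of $B$ is supported in }\{|b|\ge\gamma\}.
\end{equation}

\emph{A parametrix.} Put $\theta_\gamma=\chi(w)\theta(|b|/\gamma)$ and
$$
k_\gamma=\theta_\gamma\,\big(1-e^{-|w|^2/(h|b|)}\big)/w.
$$
Regard $\pi_\gamma$ and $k_\gamma$ as functions of $w,\overline w,b$. Composition with $A$ is given by a finite Moyal formula, and
\begin{align*}
w\#\pi_\gamma&=w\pi_\gamma+hb\,\partial_{\overline w}\pi_\gamma+O(h\gamma^{-C})=O(h\gamma^{-C}),\\
k_\gamma\#w&=wk_\gamma-hb\,\partial_{\overline w}k_\gamma+O(h^{1/2}\gamma^{-C})=\theta_\gamma-\pi_\gamma+O(h^{1/2}\gamma^{-C}).
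\end{align*}
Each derivative costs at most $h^{-1/2}\gamma^{-C}$. By the Calder\'on--Vaillancourt theorem the same bounds hold in operator norm, with a larger $C$, and $\|\Op(k_\gamma)\|\le Ch^{-1/2}\gamma^{-C}$. The first line shows that $(1-\Pi)T_\gamma$ is $O(h^{1/4}\gamma^{-C})$, and the second shows the same for $(\Op(\theta_\gamma)-T_\gamma)\Pi$. Together with (\ref{gap}) this gives (\ref{Tfix}).

Now take $\gamma=h^{\epsilon_0}$. Let $Q'$ be defined like $Q$, with $\epsilon$ replaced by a large multiple of $\epsilon_0$. Then
\begin{equation}\label{dec}
\Pi-T_\gamma\equiv\Pi\Op(1-\theta_\gamma)+Q'\,O(h^{1/4}\gamma^{-C})\,Q'.
\end{equation}
By (\ref{tube}), with $\epsilon\ll\kappa\epsilon_0$, and Proposition \ref{vol},
$$
\|\Pi\Op(1-\theta_\gamma)\delta_x\|^2\lesssim\gamma^\kappa\cN,\qquad\|\Pi\delta_x\|^2\lesssim\cN.
$$
So if $\epsilon_0$ is small, there is $c>0$ such that the right hand side of (\ref{dec}) has columns of norm $O(h^c\sqrt\cN)$, diagonal values $O(h^c\cN)$ and trace norm $O(h^c\cN)$. Integrating the Gaussian in $w$ gives
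$$
T_\gamma(x,x)=\cN(m^2+O(\gamma)),\qquad\tr(\Op(a)T_\gamma)=\cN\Big(\int a\,d\nu_z+O(\gamma)\Big).
$$
This proves the assertions on the diagonal and the trace. The second part of (\ref{dens}) follows from (\ref{gap}) and the bound on $\Pi\Op(1-\theta_\gamma)\delta_x$. Finally, the kernel of $T_\gamma$ is negligible for $|x-x'|\ge h^{1/2}\gamma^{-C}$. Choosing $\epsilon_0\ll\epsilon'$ gives (\ref{tight}).
\end{proof}

\begin{prop}\label{high}
Let $\epsilon'>0$. If $\widehat\phi(k)=0$ for $|k|\le h^{-1/2-\epsilon'}$, then
$$
\|\Pi\phi\Pi\|_\HS^2\le Ch^{\kappa\epsilon'/2}\cN\|\phi\|^2.
$$
\end{prop}

\begin{proof}
Take a partition of unity $(\chi_j)$ at scale $\sqrt h$, with centres $x_j$ and bounded overlap. The kernel of $Q$ is negligible for $|x-x'|\ge\sqrt h$. So, up to $O(h^\infty)\|\phi\|^2$, the left hand side is at most $C\sum_j\|Q\chi_j\phi Q\|_\HS^2$.

In the $j$th term we may insert $1_{Z_j}(hD)$ on both sides of $\chi_j\phi$, where $Z_j=\{\xi;\ |p(x_j,\xi)-z|\le h^{1/2-2\epsilon}\}$. That term is then at most
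$$
C\sum_k|\widehat{\chi_j\phi}(k)|^2\,\#\{\xi\in Z_j\cap2\pi h\mathbf Z^n;\ \xi+\zeta\in Z_j\},\qquad\zeta=2\pi hk.
$$
Only $|k|\ge\frac12h^{-1/2-\epsilon'}$ and $|\zeta|\le C$ contribute. A point counted here satisfies $|(\re g(x_j))\zeta\cdot(2\xi+\zeta)|\le2h^{1/2-2\epsilon}$. Applying Proposition \ref{vol} to the union of the corresponding lattice cells, we see that the number of points is $\lesssim\cN(\sqrt h|k|)^{-\kappa}$. Take $\epsilon\ll\kappa\epsilon'$.
\end{proof}

\section{Reduction to a matrix flow}

Let $H:E\to\overline E$ be equal to its transpose, and let $y$ be a positive function. On $E\oplus\overline E$ put
$$
\cK=\begin{pmatrix}0&H^*\\-H&0\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad G=(y+\cK)^{-1}.
$$
Here multiplication operators are compressed to $E\oplus\overline E$. We extend $G$ by zero, and regard it as a $2\times2$ matrix of kernels on $X$. Then $\|G\|\le1/\min y$ and
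\begin{equation}\label{ward}
G^*=JGJ,\qquad GyG^*=G^*yG=\diag(G_{11},G_{22}).
\end{equation}
These identities also hold when $y$ is any positive block diagonal operator. For a scalar function $y$, the symmetry of $H$ gives $G_{22}=G_{11}^t$ and $G_{12}=G_{12}^t$. Hence the kernels $|G_{11}|=|G_{22}|$ and $|G_{12}|=|G_{21}|$ are symmetric.

Let $W_t$, $0\le t\le1$, be a Brownian motion with values in complex white noise on $X$, so that $\mathbf E|\int fW_t|^2=t\|f\|^2$. Put
$$
H_t=\frac{A\Pi}{\varsigma\delta\sqrt\cN}+\frac{\overline\Pi W_t\Pi}{\sqrt\cN},\qquad\eta=1-t,\qquad G_t=(\eta m+\cK_t)^{-1}.
$$
The case of interest is $\varsigma=1$. We allow $\varsigma\in[1,2]$ for later use, and all estimates are uniform in $\varsigma$. Define
$$
\lambda=\cN\eta,\qquad\bG=(\eta/\cN)^{1/2}G_t,\qquad\Delta(x)=\lambda^{-1/2}\bG_{11}(x,x)-m(x).
$$
Let $S^\pm$ be the real symmetric operators with kernels
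$$
S^\pm(x,x')=|\bG_{11}(x,x')|^2\pm|\bG_{12}(x,x')|^2.
$$
By (\ref{ward}), $S^+m=m+\Delta$. Thus $L:=1+\Delta/m-S^+$ satisfies $Lm=0$ and
\begin{equation}\label{dir}
\cE(\phi):=(Lm\phi|m\phi)=\frac12\iint S^+(x,x')m(x)m(x')|\phi(x)-\phi(x')|^2dx\,dx'.
\end{equation}
A subscript $0$ refers to $t=0$.

\begin{prop}\label{init}
There is $c\in]0,1/4]$ such that the following hold.
\begin{itemize}
\item[(i)] $\|\Delta_0\|_\infty\le h^c$, $S_0^\pm\ge-h^c$, and $\cN^{-1}\tr(\Op(a)G_{0,11})=\int am^{-1}d\nu_z+o(1)$.
\item[(ii)] $\|\bG_0(x,\cdot)\|_4^4\le h^c\cN$ and $(S_0^+f|f)\le h^c(\|f\|_2^2+\cN\|f\|_1^2)$.
\item[(iii)] Every $\psi$ can be written as a constant plus $\psi_1+\psi_2$, with
$$
\|\psi_1\|_2^2+(h^c\cN)^{-1}\|\psi_2\|_\infty^2\lesssim\cE_0(\psi).
$$
\end{itemize}
\end{prop}

\begin{proof}
We decrease $c$ when necessary. Write $F=G_{0,11}$, so that $0\le F\le C\Pi$.

(i) Since $H_0\Pi'=O(h)$, we have
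\begin{equation}\label{Fm}
Fm\Pi'=\Pi'+O(h),\qquad G_{0,21}m\Pi'=O(h).
\end{equation}
By (\ref{dens}), (\ref{tight}) and the Lipschitz continuity of $m$, the function $\Pi\delta_x$ equals $m\Pi'\delta_x/m(x)$ up to $O(h^c\sqrt\cN)$ in $L^2$. Therefore
\begin{equation}\label{col}
\|F\delta_x-\Pi\delta_x/m(x)\|+\|G_{0,21}\delta_x\|=O(h^c\sqrt\cN).
\end{equation}
This gives (i), since $|F(x,x')|^2$ is a positive semi-definite kernel.

(ii) Split a function as $f=f_l+f_h$ at the frequency $k_0=h^{-1/2-1/(10n)}$. As $n\ge3$, we have $k_0^n\le Ch^{2/5}\cN$. The form with kernel $|F|^2$ is at most $C\|\Pi f\Pi\|_\HS^2$. For $f_h$ use Proposition \ref{high}. For $f_l$ use
$$
\|\Pi f_l\Pi\|^2_\HS\le C\cN\|f_l\|_2^2\le C\cN k_0^n\|f\|_1^2.
$$
With (\ref{col}) this proves the second bound. If $e\in E$ is normalized and $\|f\|_2=1$, then
$$
\Big|\int f|e|^2\Big|\le\|\Pi f_h\Pi\|_\HS+\|f_l\|_\infty\le h^c\sqrt\cN,
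$$
which gives the first bound.

(iii) Put $\cD(\phi)=\sum_k\min(1,h|k|^2)|\widehat\phi(k)|^2$. We shall prove
\begin{equation}\label{poin}
\cD(\phi)\lesssim\cE_F(\phi):=\cN^{-1}\|[\phi,F]\|_\HS^2\le C\cE_0(\phi).
\end{equation}
This suffices: split $\psi-\widehat\psi(0)$ at the frequency $h^{-1/2}$, and apply Cauchy--Schwarz to the low part, using
$$
\sum_{0<|k|\le h^{-1/2}}(h|k|^2)^{-1}\le Ch^{-n/2}\le Ch^{1/2}\cN\qquad(n\ge3).
$$

\emph{High frequencies.} Let $\phi$ be smooth and split it as $\phi_l+\phi_h$ at $h^{-1/2-\epsilon}$. Since $(1-\Pi)F=0$, Proposition \ref{high} and (\ref{col}) give
$$
\cN\cE_F(\phi_h)\ge\|\phi_hF\|_\HS^2-\|\Pi\phi_hF\|_\HS^2\ge\cN\|\phi_h\|^2/C.
$$
Let $\cE'$ be the part of $\cE_F$ coming from $|x-x'|\le r$. By (\ref{tight}) and (\ref{col}), we still have $\cE'(\phi_h)\ge\|\phi_h\|^2/C$. Bernstein's and Sobolev's inequalities give $\cE'(\phi_l)\lesssim h\|\nabla\phi_l\|^2$. By the triangle inequality for $\sqrt{\cE'}$,
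\begin{equation}\label{p1}
\cD(\phi)\lesssim\cE_F(\phi)+h\|\nabla\phi_l\|^2.
\end{equation}

\emph{Low frequencies.} Fix $\gamma$ so small that $\{b>2\gamma\}$ meets every fibre, and let $T=T_\gamma\equiv QTQ$. By (\ref{Tfix}) and (\ref{Fm}), $FmT-T\equiv Q\,O(h^{1/4})\,Q$. For a vector field $v$, put $\|v\|_*=\|v\|+h\|\nabla^2v\|$ and
$$
Y=\sum_jhD_j\,v_j,\qquad I(v)=\tr\big(mTYA[\phi,F]\big).
$$
Commuting $v_j$ with $A$, and using $w=O(r)$ on the support of the symbol of $Q$, we get $\|QYA\|_\HS\lesssim\sqrt{h\cN}\|v\|_*$. Hence
\begin{equation}\label{Iup}
|I(v)|\lesssim\sqrt h\,\cN\|v\|_*\cE_F(\phi)^{1/2}.
\end{equation}

To compute $I(v)$, suppose first that $v$ is supported in a ball of radius $\sqrt h$. Let $U$ be the concentric ball of radius $r$. The kernel of $mTYA$ is negligible outside $U\times U$. So, at the cost $O(h^\infty)\|v\|_*\cD(\phi)^{1/2}$, we may replace $\phi$ by $\psi=\chi_U(\phi-\phi_U)$. Here $\chi_U\in C_0^\infty(2U)$ equals $1$ on $U$, and $\phi_U$ is the mean over $2U$. Then
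\begin{align*}
I(v)={}&\tr(TY[A,\psi])+\tr(\psi\,AT\,Y)\\
&+\tr(\psi(FmT-T)YA)-\tr(\psi mTY\,AF).
\end{align*}
We have $AT\equiv Q\,O(h)\,Q$, $AF\equiv Q\,O(h^{3/4})$, and $\|fQ\|_\HS\lesssim\sqrt\cN\|f\|$ for every function $f$. So each of the last three traces is $\lesssim h^{3/4}\cN\|v\|_*\|\psi\|$.

For the first trace, use $[A,\psi]=2(g\,hD\psi)\cdot hD-h^2\operatorname{div}(g\nabla\psi)$. The functions $\cN^{-1}(ThD_j)(x,x)$ and
$$
\mathbf M_{kj}(x)=\cN^{-1}(hD_kThD_j)(x,x)=\int\xi_k\xi_j\,\theta(b/\gamma)\,b\,d\sigma_{z,x}+O(\sqrt h)
$$
are bounded in $C^\infty$, as one sees by using $w/\sqrt h$ as an integration variable. The matrix $\mathbf M$ is uniformly invertible, because no open piece of a fibre lies in a hyperplane. Integrating by parts twice in the term with $\operatorname{div}(g\nabla\psi)$, we obtain
$$
\Big|I(v)-\frac{2h\cN}i\int(g\mathbf Mv)\cdot\nabla\phi\Big|\lesssim h^{3/4}\cN\|v\|_*\big(\|\psi\|+O(h^\infty)\cD(\phi)^{1/2}\big).
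$$

For general $v$, sum over a partition of unity at scale $\sqrt h$. The corresponding functions $\psi$ satisfy $\sum\|\psi\|^2\lesssim\cD(\phi)$. Choose $g\mathbf Mv=\nabla\overline{\phi_l}$, so that $\|v\|_*\lesssim\|\nabla\phi_l\|$. Then (\ref{Iup}) gives
$$
\sqrt h\|\nabla\phi_l\|\lesssim\cE_F(\phi)^{1/2}+h^{1/4}\cD(\phi)^{1/2}.
$$
Insert this in (\ref{p1}) and absorb the last term. This proves (\ref{poin}).
\end{proof}

Realize $q_\omega$ as the Fourier truncation of $W_1$. If $R_0$ is large, products of two elements of $E$ have only $O(h^\infty)$ mass outside the frequencies in (\ref{model}). Hence, for $\varsigma=1$, w.o.p.
\begin{equation}\label{link}
H_1=(\delta\sqrt\cN)^{-1}\,\overline\Pi(P_\omega-z)\Pi+O(h^{2n}).
\end{equation}

It is convenient to make $X$ finite. Divide it into cubes of side $\asymp h^{C_0}$, and let $\mathsf A$ be the operator of averaging over these cubes. Transport $E$, and the operators on it, by the isometry $\mathsf A\Pi(\Pi\mathsf A\Pi)^{-1/2}$, and replace $m,W_t$ by their averages. The kernels of $\Pi$ and $G_0$, and w.o.p.\ the matrix $H_1$, change by $O(h^{C_0-C})$.

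For $C_0$ large, (\ref{link}) and Proposition \ref{init} remain true for step functions. In (iii) the error is absorbed because $\cD(\psi)\ge h\|\psi-\widehat\psi(0)\|^2$. From now on, $X$ is a finite probability space with polynomially many points, and all the objects above are defined on it.

\section{Estimates along the flow}

Put $\beta=c/4$, and let $t_*=1-\eta_*$ be the time at which $\lambda=h^{-c/2}$. We use the variable $s=\ln(1/\eta)$, which stays below $C\ln(1/h)$. The operators
$$
\widehat L=\frac{L_0}{\eta+(1-\eta)L_0},\qquad\widehat S=\frac{\eta S_0^-}{1+(1-\eta)S_0^-}
$$
solve $\partial_s\widehat L=\widehat L-\widehat L^2$ and $\partial_s\widehat S=-\widehat S-\widehat S^2$.

\begin{prop}\label{flow}
W.o.p., for all $t\le t_*$ and all $x$,
\begin{gather}
\|\Delta\|_\infty\le h^{\beta/3},\qquad\|\bG(x,\cdot)\|_4^4\le h^\beta\lambda,\label{b1}\\
-h^{\beta/5}\widehat L\le L-\widehat L\le h^{\beta/5}\widehat L,\qquad\|S^--\widehat S\|\le h^{\beta/5}.\label{b2}
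\end{gather}
If $B=O(1)$ is a deterministic operator on $E$, then w.o.p.\ $\cN^{-1}\tr(BG_{t,11})$ varies by $o(1)$ on $[0,t_*]$.
\end{prop}

\begin{proof}
Stop the process when one of the four bounds is first attained. We show that w.o.p.\ all four hold with a better power of $h$ up to that time. By continuity, this proves them.

Before the stopping time, the rows and columns of $\bG$ are bounded in $L^2$, since $S^+m=m+\Delta$. By interpolation,
\begin{equation}\label{norms}
\|\bG\|_{2\to2}\le C\lambda^{-1/2},\qquad\|\bG\|_{2\to4}\le C\lambda^{-1/4},\qquad\|\bG\|_{2\to\infty}\le C.
\end{equation}

We use two standard facts. First, let $M=\int\sum_jM_j\,dB_j$ be a self-adjoint matrix martingale of polynomial dimension, driven by real Brownian motions. If $\int\|\sum_jM_j^2\|ds\le\sigma^2$, then $\sup\|M\|\lesssim\sigma$ w.o.p. This follows from It\^o's formula for $\tr e^{\pm\theta M}$. Second, suppose
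$$
dY=(-\Lambda Y-Y\Lambda+Z)ds+dM,\qquad Y_0=0,\quad0\le\Lambda\le C.
$$
Duhamel's formula for $Y-M$ then gives
\begin{equation}\label{duh}
\|Y\|\le C(1+s)\sup(\|M\|+\|Z\|).
\end{equation}

\emph{Step 1: the equations.} Reparametrize $W$ so that it has unit intensity in $s$. Since $dW\,dW=0$, It\^o's formula gives
\begin{equation}\label{sde}
d\bG=-\tfrac12\bG\,ds-\sqrt\lambda\,\bG\Delta\bG\,ds-\bG\begin{pmatrix}0&d\overline W\\-dW&0\end{pmatrix}\bG.
\end{equation}
Consequently,
\begin{equation}\label{sde2}
d\Delta=-S^-\Delta\,ds+dM^\Delta,\qquad dS^\pm=\big(-S^\pm\pm(S^\pm)^2+Z^\pm\big)ds+dM^\pm.
\end{equation}
Here the $M$'s are martingales, and $Z^\pm$ comes from the second term of (\ref{sde}). The kernel of $Z^\pm$ is a sum of products of entries of $\overline\bG$ and $\sqrt\lambda\,\bG\Delta\bG$. Schur's test gives $\|Z^\pm\|\le C\|\Delta\|_\infty$.

Insert the equation for $S^+$ in (\ref{dir}). Since $\Delta$ commutes with $\phi$,
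$$
[\bG\Delta\bG,\phi]=[\bG,\phi]\Delta\bG+\bG\Delta[\bG,\phi].
$$
As $\|[\bG,\phi]\|_\HS^2\asymp\cE(\phi)$, the contribution of $Z^+$ is $O(\|\Delta\|_\infty)\cE(\phi)$. For the contribution of $(S^+)^2$, put $k_y(x)=S^+(y,x)m(x)$. Then
$$
\frac12\iint k_y(x)k_y(x')|\phi(x)-\phi(x')|^2=(m+\Delta)(y)\int k_y|\phi-\phi(y)|^2-|L(m\phi)(y)|^2.
$$
Integrating in $y$, we obtain
\begin{equation}\label{sdeL}
dL=(L-L^2+Z)ds+dM^L,\qquad|(Zf|f)|\le C\|\Delta\|_\infty(Lf|f).
\end{equation}

\emph{Step 2: the quadratic variations.} Let $\bG',\bG''$ be any two entries of $\bG$. For a kernel $k$, put
$$
I_y(\psi)=\iint\psi(x)k(x,x')\bG'(x,y)\bG''(y,x')\,dx\,dx'.
$$
Taking the supremum over $\|\psi_1\|_2\le a_1$ and $\|\psi_2\|_\infty\le a_2$, we claim that
\begin{equation}\label{qv}
\int\sup|I_y(\psi_1+\psi_2)|^2dy\le C\big(h^{\beta/2}a_1^2+\lambda^{-1}a_2^2\big)\|k\|_\HS^2.
\end{equation}
Indeed, let $\widetilde k(x,y)=\int\bG''(y,x')k(x,x')dx'$. By Cauchy--Schwarz and H\"older, the two contributions are at most
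$$
a_1^2\int\|\bG'(x,\cdot)\|_4^2\,\|\widetilde k(x,\cdot)\|_4^2\,dx\qquad\text{and}\qquad Ca_2^2\|\widetilde k\|_\HS^2.
$$
Now use (\ref{b1}) and (\ref{norms}).

Let $\phi,\psi$ be real. In $(dM^-\phi|\psi)$, the coefficients of $dW(y)$ and $d\overline W(y)$ are sums of terms $\pm I_y(\psi)$ and their conjugates, with $|k|\le|\bG(x,x')||\phi(x')|$. By (\ref{qv}) with $a_2=0$, w.o.p.
\begin{equation}\label{M1}
\|M^-\|\lesssim h^{\beta/4}.
\end{equation}

The same description applies to $(dM^Lm\phi|m\psi)$, after splitting the factor $\psi(x)-\psi(x')$ and exchanging $x,x'$ in the second term. Now
$$
|k|\le C|\bG(x,x')|\,|\phi(x)-\phi(x')|,\qquad\|k\|_\HS^2\le C(\widehat Lm\phi|m\phi),
$$
and we may first subtract any constant from $\psi$.

On $m^\perp$ we have $\widehat L^{-1}=(1-\eta)+\eta L_0^{-1}$. Hence any $f=m\psi\perp m$ with $(\widehat Lf|f)\le1$ can be written as
$$
f=(1-\eta)\widehat Lf+\eta L_0^{-1}\widehat Lf=f'+f'',\qquad\|f'\|\le1,\quad(L_0f''|f'')\le\eta.
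$$
Apply Proposition \ref{init}(iii) to $f''/m$. We may then use (\ref{qv}) with $a_1^2\lesssim1$ and $a_2^2\lesssim h^c\lambda$. With $U=\widehat L^{-1/2}$ on $m^\perp$, this gives w.o.p.
\begin{equation}\label{M2}
\Big\|\int U\,dM^L\,U\Big\|\lesssim h^{\beta/4}.
\end{equation}

\emph{Step 3: improvement of (\ref{b2}).} By (\ref{sdeL}), $Y=U(L-\widehat L)U$ satisfies
$$
dY=\big(-\tfrac12\widehat LY-\tfrac12Y\widehat L-Y\widehat LY+UZU\big)ds+U\,dM^L\,U.
$$
By (\ref{duh}) and (\ref{M2}),
$$
\|Y\|\lesssim h^{\beta/4}+h^{2\beta/5}+h^{\beta/3}\ll h^{\beta/5}.
$$
The difference $S^--\widehat S$ is treated in the same way, using (\ref{M1}) and $\Lambda=\frac12+\widehat S$.

\emph{Step 4: the diagonal.} The quadratic variation of $M^\Delta(x)$ grows at rate at most $C\lambda^{-1}\|\bG(x,\cdot)\|_4^4\le Ch^\beta$. So $\|M^\Delta\|_\infty\lesssim h^{\beta/2}$ w.o.p.

We have $\|S^-\|_{2\to2}\le2e^{-s}+h^{\beta/5}$ and $\|S^-\|_{\infty\to\infty}\le C$. By interpolation, $\int\|S^-\|_{q\to q}\,ds\le C_q$ for each fixed $2\le q<\infty$. Gronwall's lemma and (\ref{sde2}) give $\|\Delta\|_q\lesssim h^{\beta/2}$. Also $\|S^-\|_{q\to\infty}\le C\lambda^{1/q}$, by (\ref{b1}). Using the equation once more, with $q$ large, we get $\|\Delta\|_\infty\lesssim h^{\beta/2}$.

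\emph{Step 5: the fourth moment.} By duality, Proposition \ref{init}(iii) gives
\begin{equation}\label{trans}
(L_0^{-1}f|f)\lesssim\|f\|_2^2+h^c\cN\|f\|_1^2,\qquad f\perp m.
\end{equation}
Since $0\le L_0\le1+Ch^c$, we have
$$
-Ch^c\le1-\widehat L\le1-L_0+Ch^c,\qquad1-\widehat L\le\eta L_0^{-1}\ \text{ on }m^\perp.
$$
Use the first upper bound and Proposition \ref{init}(ii) when $\eta\ge h^{c/2}$, and the second one and (\ref{trans}) otherwise. As $\lambda\ge h^{-c/2}$, we get for every $f$
$$
\|(1-\widehat L)f\|_2^2\lesssim h^{c/2}\big(\|f\|_2^2+\lambda\|f\|_1^2\big).
$$
Moreover $S^+=1-\widehat L+O(h^{\beta/5})$. Taking $f=S^+(x,\cdot)$ yields
\begin{equation}\label{sq}
\|(S^+)^2(x,\cdot)\|_2^2\le Ch^{7\beta/5}\lambda.
\end{equation}

Integrate (\ref{sde}) with the factor $e^{s/2}$. W.o.p., each entry of the martingale term is at most $h^{-\epsilon}$ times the square root of its quadratic variation, up to a negligible additive error. This follows by a time change to Brownian motion. That quadratic variation is at most $C\int_0^se^{s'-s}(S^+_{s'})^2(x,x')\,ds'$. By (\ref{sq}) and $\lambda_{s'}=e^{s-s'}\lambda_s$, the martingale term has rows of $L^4$ norm $\lesssim h^{7\beta/20}\lambda^{1/4}$.

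By (\ref{norms}), the drift term contributes at most $Ch^{\beta/3}\lambda^{1/4}$. The initial term contributes at most $h^{c/4}\lambda^{1/4}$. All three are much smaller than $h^{\beta/4}\lambda^{1/4}$. This closes the bootstrap.

Finally, $\cN^{-1}\tr(BG_{t,11})=\lambda^{-1/2}\tr(B\bG_{11})$. By (\ref{sde}), its drift is $O(\|\Delta\|_\infty)$ and its quadratic variation grows at rate $O(\lambda^{-1})$. This gives the last assertion.
\end{proof}

\section{End of the proof}

Take $\varsigma=1$ and condition on the flow up to $t_*$. In this section we rescale by $\eta_*$ and write
$$
\lambda=h^{-c/2},\qquad\cK=\cK_{t_*}/\eta_*,\qquad G=(m+\cK)^{-1}=\sqrt\lambda\,\bG.
$$
Then $\cK_1/\eta_*=\cK+\cX$, where $\cX$ is the compression of $\lambda^{-1/2}\left(\begin{smallmatrix}0&\overline W\\-W&0\end{smallmatrix}\right)$ and $W$ is a new unit white noise. Its covariance map is
$$
\cS[Y]:=\mathbf E\,\cX^*Y\cX=\lambda^{-1}\diag\big(Y_{22}(x,x),Y_{11}(x,x)\big).
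$$
We first record two consequences of Proposition \ref{flow}, both valid w.o.p.

\emph{Mixing.} By (\ref{trans}), $\eta_*\|L_0^{-1}\|\lesssim h^{c/2}$ on $m^\perp$. So at time $t_*$, the operator $S^+$ is within $O(h^{\beta/5})$ of the projection on $m$, and $\|S^-\|=O(h^{\beta/5})$. Both are bounded on $L^\infty$, and are $O(\sqrt\lambda)$ from $L^2$ to $L^\infty$. Neumann series in $(1+\Delta/m)^{-1}S^+$ and in $S^-$ therefore show that
\begin{equation}\label{mix}
L^{-1}\text{ on }m^\perp\text{ and }(1+S^-)^{-1}\text{ are }O(1)\text{ in the }L^\infty\text{ norm}.
\end{equation}

\emph{A weight.} Let $\theta=2^j$, with $1\le\theta\le1/\eta_*$, and choose $\varsigma\in[1,2]$ such that $\varsigma-t_*/\varsigma=\theta\eta_*$. Then $H_{t_*}/\varsigma$ has the law of the flow with parameter $\varsigma$ at time $t_*/\varsigma^2$. By (\ref{b1}), the diagonal blocks of $(\theta m+\cK)^{-1}$ have diagonal values $O(\lambda)$, and rows with $\|\cdot\|_4^4\le Ch^\beta\lambda^3/\theta$. Define a positive block diagonal operator $\Omega$ on $E\oplus\overline E$ by
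$$
\Omega^2=\eta_*+\sum_\theta\re(\theta m+\cK)^{-1}.
$$
Each summand is comparable to $\theta(\theta^2-\cK^2)^{-1}$. Thus
\begin{equation}\label{Om}
\begin{gathered}
(1-\cK^2)^{-1/2}/C\le\Omega^2\le C,\\
\|\cS[\Omega^2]\|\le C\ln(1/h),\qquad\|\Omega^2(x,\cdot)\|_4^4\le Ch^\beta\lambda^3.
\end{gathered}
\end{equation}

We shall use the following result \cite[Theorem 2.10]{BBH}. Let $Y=Y_0+\sum g_jY_j$, with self-adjoint $d\times d$ matrices $Y_j$ and independent real standard Gaussians $g_j$. Let
$$
Y_{\rm free}=Y_0\otimes1+\sum Y_j\otimes(\ell_j+\ell_j^*),
$$
where the $\ell_j$ are the creation operators on the full Fock space, so that $\ell_j^*\ell_k=\delta_{jk}$. Put $\sigma^2=\|\sum_{j\ge1}Y_j^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $Y$. Then, with probability at least $1-e^{-t^2}$, the spectrum of $Y$ lies within distance
\begin{equation}\label{bbh}
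C\big(\sqrt{v\sigma}\,(\ln d)^{3/4}+vt\big)
\end{equation}
of the spectrum of $Y_{\rm free}$. The constant is universal.

\begin{prop}\label{last}
Let $B=O(1)$ be self-adjoint on $E$, determined by the flow up to $t_*$, with $\tr(BG_{11})=0$. For each fixed $\gamma\in]0,1]$, w.o.p.
$$
(Bu|u)\ge-2\gamma(mu|u)-C_\gamma\,\eta_*^{-2}\|H_1u\|^2\qquad\text{for all }u\in E.
$$
\end{prop}

\begin{proof}
\emph{Step 1: a perturbed weight.} Extend $B$ by zero to $E\oplus\overline E$, and put $f_j(x)=\lambda^{-1}(GBG^*)_{jj}(x,x)$ for $j=1,2$. These functions are real and bounded, and $f_1+f_2\perp m$ by (\ref{ward}). By (\ref{mix}) there are bounded real functions $\psi_j,\varphi_j$ such that
\begin{align*}
L(\psi_1-\psi_2)&=f_1+f_2,&(1+S^-)(\psi_1+\psi_2)&=f_2-f_1+2\gamma m,\\
L(\varphi_1+\varphi_2)&=-f_1-f_2,&(1+S^-)(\varphi_1-\varphi_2)&=f_1-f_2.
\end{align*}
Write $\psi=\diag(\psi_1,\psi_2)$ and $\varphi=\diag(\varphi_1,\varphi_2)$. For a constant $0<\vartheta\ll\gamma$, set
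$$
\Theta=m+\vartheta(B+\psi),\qquad\widetilde G=(\Theta+\cK)^{-1},\qquad\Phi=m+\vartheta(\psi+\varphi).
$$
The rows of $G$ have squared norm $O(\lambda)$, so the resolvent identity gives
$$
\cS[\widetilde G]=m+\Delta-\vartheta\cS[G(B+\psi)G]+O(\vartheta^2).
$$
With $S'=(S^++S^-)/2$ and $S''=(S^+-S^-)/2$, we have
\begin{align*}
\cS[G(B+\psi)G]&=\diag(-f_2-S''\psi_1+S'\psi_2,\ f_1+S'\psi_1-S''\psi_2),\\
\cS[G^*(\varphi-B)G]&=\diag(-f_2+S''\varphi_1+S'\varphi_2,\ -f_1+S'\varphi_1+S''\varphi_2).
\end{align*}
By our choice of $\psi$ and $\varphi$, these equal $\gamma m-\psi+o(1)$ and $\varphi+o(1)$ respectively. Therefore, for $h$ small,
\begin{equation}\label{mde}
\Theta-\cS[\widetilde G]=\vartheta(B+\gamma m)+O(\vartheta^2).
\end{equation}
By (\ref{ward}), $\cS[\widetilde G^*\Theta\widetilde G]=\cS[\widetilde G]$. Since $\Phi=\Theta+\vartheta(\varphi-B)$, it follows that
\begin{equation}\label{stab}
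\cS[\widetilde G\Phi\widetilde G^*]=\cS[\widetilde G^*\Phi\widetilde G]=\Phi-\vartheta\gamma m+O(\vartheta^2)\le(1-\vartheta\gamma/C)\Phi.
\end{equation}

\emph{Step 2: the free model.} From now on constants may depend on $\gamma$. For $0\le r\le1$, put
$$
\mathcal A_r=\Theta+\cK+r\cX-r^2\cS[\widetilde G].
$$
Write $\cX=\sum g_j\cX_j$, with $\cX_j$ skew-adjoint, and let $\cC=\sum\cX_j\otimes\ell_j$. The free version of $\cX$ is $\cC-\cC^*$, and $\cC^*Y\cC=\cS[Y]$. Hence
$$
\mathcal A_{r,\rm free}=(1-r\cC^*\widetilde G)\,\widetilde G^{-1}\,(1+r\widetilde G\cC).
$$
By (\ref{stab}), both $\widetilde G\cC$ and $\widetilde G^*\cC$ become uniform strict contractions after conjugation by $\Phi^{1/2}$. So the two outer factors have bounded inverses.

Expand $\widetilde G$ to second order around $(1+\cK)^{-1}$. Then (\ref{Om}) gives $\|\Omega^{-1}\widetilde G\Omega^{-1}\|\le C$. It also gives $\|\Omega\cC\|^2\le C\ln(1/h)$. Using
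$$
(1+r\widetilde G\cC)^{-1}=1-r\widetilde G\cC(1+r\widetilde G\cC)^{-1}
$$
and the analogous formula for the other factor, we conclude that
\begin{equation}\label{inv}
\|(\Omega J\mathcal A_{r,\rm free}\Omega)^{-1}\|\le C\ln(1/h).
\end{equation}

\emph{Step 3: return to the random matrix.} Write $\Omega=\diag(\Omega_1,\Omega_2)$. The covariance of $\Omega J\cX\Omega$ is described by the quadratic form $f\mapsto\lambda^{-1}\|\Omega_2f\Omega_1\|_\HS^2$. By (\ref{Om}), the rows of its kernel have squared $L^2$ norm at most $Ch^\beta\lambda$. Its orthonormal eigenfunctions $e_j$ with eigenvalue larger than $h^{\beta/4}$ therefore satisfy
$$
\sum_j|e_j(x)|^2\le Ch^{\beta/2}\lambda.
$$

Split $W$ into its component along the $e_j$ and the remainder. The first component contributes a matrix with $\sigma^2\le Ch^{\beta/2}$. Its norm is $\lesssim h^{\beta/4}$ w.o.p., and so is the norm of its free version. The remainder contributes a matrix with $v^2\le Ch^{\beta/4}$ and $\sigma^2\le C\ln(1/h)$.

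By (\ref{bbh}) and (\ref{inv}), w.o.p.\ the self-adjoint matrix $\Omega J\mathcal A_r\Omega$ has no spectrum within $1/(C\ln(1/h))$ of zero. Using a polynomially fine net in $r$, we see that w.o.p.\ $J\mathcal A_r$ is invertible for all $r\in[0,1]$.

Write
$$
J\mathcal A_r=\begin{pmatrix}U_r&Z_r^*\\Z_r&-V_r\end{pmatrix},\qquad Z_1=H_1/\eta_*.
$$
By (\ref{mde}), $V_r\ge V_1\ge\vartheta\gamma m/2$ and $U_1\le\vartheta(B+2\gamma m)$. The Schur complement $U_r+Z_r^*V_r^{-1}Z_r$ is invertible for every $r$ and positive at $r=0$. So it is positive at $r=1$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\mu_z$ depends continuously on $z$, it suffices to consider $z$ in a net of mesh $\delta h^n$, real $a$, and normalized $u$ with $\|(P_\omega-z)u\|\le2\delta h^n$.

W.o.p.\ $\|q_\omega\|_\infty\le h^{-n(M+1)-1}$, and
$$
\|(1-\Pi)u\|\le h^{-3/4}\|Au\|\le h^{-3/4}\delta\,(1+\|q_\omega\|_\infty).
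$$
If $N$ is large, then $u=\Pi u+o(1)$ and $\|\overline\Pi(P_\omega-z)\Pi u\|\le3\delta h^n$. By (\ref{link}), $\|H_1\Pi u\|=o(\eta_*)$.

Put $c_a=\tr(\Op(a)G_{11})/\tr(mG_{11})$. By Propositions \ref{init}(i) and \ref{flow},
$$
c_a=\frac{\int am^{-1}d\nu_z}{\int d\nu_z}+o(1).
$$
Apply Proposition \ref{last} to $B=\pm\Pi(\Op(a)-c_am)\Pi$. W.o.p., for all the functions $u$ under consideration,
$$
(\Op(a)u|u)=c_a(mu|u)+O(\gamma).
$$
The same formula holds for a symbol equal to $1$ near $p^{-1}(K)$, and then the left hand side is $1+o(1)$. Dividing the two formulas gives (\ref{que}) with $C\gamma$ in place of $\gamma$, where $C$ is independent of $\gamma$. Since $\gamma$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{as}]
Apply Theorem \ref{main} to a countable dense family of symbols and to a sequence of values of $\gamma$ tending to $0$. The failure probabilities are summable along $h_j$. The Borel--Cantelli lemma and the continuity of $z\mapsto\mu_z$ give the first assertion. Since $\mu_z$ has total mass one, the second follows by projection to $X$.
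\end{proof}

\begin{thebibliography}{DYYY}

\bibitem[BBH]{BBH} A.~Bandeira, M.~Boedihardjo, R.~van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023); arXiv:2108.06312.

\bibitem[BVZ]{BVZ} A.~Basak, M.~Vogel, O.~Zeitouni, \emph{Localization of eigenvectors of non-Hermitian banded noisy Toeplitz matrices}, arXiv:2103.17148.

\bibitem[Be]{Be} N.~Bertoni, \emph{A probabilistic Weyl law for quantized tori with random potentials}, arXiv:2611.36359.

\bibitem[BDH]{BDH} A.~Black, R.~Drogin, F.~Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, preprint, 2025.

\bibitem[BMS]{BMS} W.~Bordeaux Montrieux, J.~Sj\"ostrand, \emph{Almost sure Weyl asymptotics for non-self-adjoint elliptic operators on compact manifolds}, arXiv:0903.2937.

\bibitem[Bo]{Bo} L.~Boutet de Monvel, \emph{Hypoelliptic operators with double characteristics and related pseudo-differential operators}, Comm. Pure Appl. Math. 27 (1974).

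\bibitem[CEHS]{CEHS} G.~Cipolloni, L.~Erd\H os, J.~Henheik, D.~Schr\"oder, \emph{Optimal lower bound on eigenvector overlaps for non-Hermitian random matrices}, arXiv:2301.03549.

\bibitem[DSZ]{DSZ} N.~Dencker, J.~Sj\"ostrand, M.~Zworski, \emph{Pseudospectra of semiclassical (pseudo-)differential operators}, Comm. Pure Appl. Math. 57 (2004).

\bibitem[DYYY]{DYYY} S.~Dubova, F.~Yang, H.-T.~Yau, J.~Yin, \emph{Delocalization of non-mean-field random matrices in dimensions $d\ge3$}, preprint, 2025.

\bibitem[Ha]{Ha} M.~Hager, \emph{Instabilit\'e spectrale semiclassique d'op\'erateurs non-autoadjoints II}, Ann. Henri Poincar\'e 7 (2006).

\bibitem[HS]{HS} M.~Hager, J.~Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators}, Math. Ann. 342 (2008).

\bibitem[Le]{Le} F.~Lehner, \emph{Computing norms of free operators with matrix coefficients}, Amer. J. Math. 121 (1999).

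\bibitem[PH]{PH} E.~Parmaksiz, R.~van Handel, \emph{Computing extreme singular values of free operators}, arXiv:2510.23987.

\bibitem[Sj]{Sj} J.~Sj\"ostrand, \emph{Eigenvalue distribution for non-self-adjoint operators on compact manifolds with small multiplicative random perturbations}, arXiv:0809.4182.

\bibitem[SW]{SW} P.~von Soosten, S.~Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).

\bibitem[SS]{SS} D.~Spielman, N.~Srivastava, \emph{Graph sparsification by effective resistances}, SIAM J. Comput. 40 (2011).

\bibitem[Vo]{Vo} M.~Vogel, \emph{Pseudospectra and eigenvalue asymptotics for disordered non-selfadjoint operators in the semiclassical limit}, arXiv:2410.04841.

\bibitem[YY]{YY} H.-T.~Yau, J.~Yin, \emph{Delocalization of one-dimensional random band matrices}, preprint, 2025.

\bibitem[Zw]{Zw} M.~Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

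\end{thebibliography}
\end{document}
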